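# Perfectly Flat Littlewood Series Exist

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that if a sequence $a_0\ge a_1\ge\cdots>0$ with $\sum a_n^2=1$ decreases sufficiently slowly, then there are signs $\varepsilon_n\in\{-1,1\}$ such that $\big|\sum\varepsilon_na_nz^n\big|=1$ almost everywhere on the unit circle. Equivalently, every aperiodic autocorrelation of the sequence $(\varepsilon_na_n)$ is exactly zero.

## 1. Introduction

Given a sequence $a_0\ge a_1\ge\cdots>0$ with $\sum a_n^2=1$, let us call
$$f(z)=\sum_{n\ge0}\varepsilon_na_nz^n,\qquad \varepsilon_n\in\{-1,1\},$$
a *Littlewood series* with weights $(a_n)$, and write $R_n:=\sum_{l\ge n}a_l^2$. We say that $f$ is *perfectly flat* if $|f|=1$ almost everywhere on the unit circle, that is, if $f$ is an inner function. This holds if and only if
$$\sum_{n\ge0}\varepsilon_n\varepsilon_{n+h}\,a_na_{n+h}=0\qquad\text{for every }h\ge1.$$
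We prove that these infinitely many equations can be solved by a choice of signs alone.

**Theorem 1.1.** *There exist a constant $c>0$ and a function $\Psi$, with $\Psi(n)>n$, such that the following holds. If $a_0\ge a_1\ge\cdots>0$, $\sum a_n^2=1$ and*
$$R_n-R_{\Psi(n)}\le cR_n^8\qquad\text{for every }n\ge0,\tag{1}$$
*then there exists a perfectly flat Littlewood series with weights $(a_n)$.*

Condition (1) only asks that the mass be spent slowly. For example, it holds when $R_n=(1+c\lambda(n))^{-1/7}$, where $\lambda$ is any concave, increasing, unbounded function with $\lambda(0)=0$ and $\lambda(\Psi(n))\le\lambda(n)+1$. Some such condition is needed. The Schwarz–Pick lemma forces $a_1\le1-a_0^2$, and Newman and Shapiro [15] showed that an inner function with coefficients $o(1/n)$ is a finite Blaschke product.

The question of how flat a sum with coefficients of prescribed size can be goes back to Erdős [6] and Littlewood [12]. For polynomials with $N$ coefficients $\pm1$, the Rudin–Shapiro construction [18] gives the upper bound $O(\sqrt N)$. Balister, Bollobás, Morris, Sahasrabudhe and Tiba [2] proved that the modulus can be kept between two constant multiples of $\sqrt N$. Kahane [9] obtained modulus $(1+o(1))\sqrt N$ with complex unimodular coefficients (see also [3]), and OpenAI [16, 17] recently achieved this with real signs.

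A polynomial with two or more terms cannot have constant modulus, so the error can be removed completely only for infinite series. For these, Salem (see [20, Chapter V]) chose complex phases that make a regular square-summable series continuous. De Leeuw, Kahane and Katznelson [4] found continuous functions whose coefficients dominate any given square-summable sequence. In Theorem 1.1 the modulus of the function and the moduli of its coefficients are both prescribed exactly. We know of no earlier theorem of this kind, even with complex phases.

The result has two limitations. The function $\Psi$ grows extremely fast, so we cannot treat weights such as $n^{-2/3}$. We also obtain no rate of flatness for a single polynomial with coefficients $\pm1$.

Building an inner function from small increments that fit inside the remaining room is an old idea; see Aleksandrov [1]. To obtain increments with real signs, we use the auxiliary function of [16, 17] and the method, introduced there, of packing quadratic waves by means of a hypergraph matching. The main new ingredient is a way to confine the spectrum of a sign sequence to any sufficiently pseudorandom set, together with a random walk that keeps the remaining room pseudorandom.

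## 2. Outline of the proof

Write $\mathbb T=\mathbb R/\mathbb Z$ and $e(\theta)=e^{2\pi i\theta}$, and let $\|\theta\|$ denote the distance to the nearest integer. We regard polynomials as functions $\sum f_ne(n\theta)$ on $\mathbb T$. The letter $C$ denotes absolute constants.

By Parseval's identity, it is enough to choose the signs so that $|f|\le1$. We do so in rounds. Say that a polynomial $f$ with real coefficients is *good* if $\|f\|_2<1$ and
$$1-|f(\theta)|^2\ge0.99\,\big(1-\|f\|_2^2\big)\qquad\text{for every }\theta\in\mathbb T.$$
The zero polynomial is good.

**Theorem 2.1.** *There exist $c$ and $\Psi$ such that, if $(a_n)$ is as in Theorem 1.1 and $\sum_{l<n}\varepsilon_la_le(l\theta)$ is good, then the signs can be extended to some $n'>n$ so that $\sum_{l<n'}\varepsilon_la_le(l\theta)$ is good and $R_{n'}\le0.6R_n$.*

### 2.1. Strategy

In one round we add many small blocks of terms. At each $\theta$, the partial sum then performs a random walk in the unit disc. We must stop this walk when it comes close to the boundary, so the next block must be negligible wherever the walk has stopped.

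A sign sequence cannot be confined to an arbitrary set of frequencies (see, for example, [5]). We will show that it can be confined to any set that is uniform in the sense of Gowers, even when the local density of the set is modulated by a function $\rho$. This modulation lets us correct the errors left by earlier rounds. We can also make the new block take pseudorandom values, so that the set on which the walk is still running stays uniform.

### 2.2. The two ingredients

The first ingredient rounds coefficients to signs. Its error does not depend on the number of dyadic scales involved.

**Theorem 2.2.** *Let $(b_n)_{n\in J}$ be positive and non-increasing on a finite interval $J$ with least element $n_1\ge0$, and let $x_n\in[-1,1]$. Put*
$$V:=(n_1+1)b_{n_1}^2+\sum_{n\in J}b_n^2,\qquad D:=\sum_{n\in J}b_n^2(1-|x_n|).$$
*There are signs $\varepsilon_n$ with $\big\|\sum_{n\in J}(\varepsilon_n-x_n)b_ne(n\theta)\big\|_\infty\le CV^{1/3}D^{1/6}$.*

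The second ingredient signs one block. Call $(b_n)_{n\in J}$ *$N$-regular* if
- $J\subseteq[N,\infty)$ is a finite interval,
- the $b_n$ are positive and non-increasing, with $(n+1)b_n^2\le1$, and
- $1\le\sum b_n^2\le1+1/N$.

A *test function* is a measurable map $\Gamma:\mathbb T\times\mathbb C\to[-1,1]$ that is $1$-Lipschitz in its second variable. The Gowers norms $\|\cdot\|_{U^k}$ are recalled in Section 4.

**Theorem 2.3.** *Let $\rho\ge15/16$ be an even trigonometric polynomial with mean $1$, and let $K\ge1$, $\delta>0$ and $j\ge2$. There exist $k\ge2$ and $\eta>0$, and for each $\Lambda$ a number $N_0$, with the following property.*

*Let $q:\mathbb T\to[0,1]$ be even and $\Lambda$-Lipschitz, with $\|Kq/\rho-1\|_{U^k}\le\eta$. Let $(b_n)$ be $N_0$-regular, and let at most $1/\delta$ test functions be given. Then there are signs such that $B(\theta)=\sum\varepsilon_nb_ne(n\theta)$ satisfies:*

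*(i) $|B|\le\sqrt K+\delta$ everywhere, and $|B|\le\delta$ wherever $q=0$;*

*(ii) for each given test function $\Gamma$,*
$$\Big\|\Gamma(\theta,B(\theta))-(1-q(\theta))\Gamma(\theta,0)-q(\theta)\int_0^1\Gamma\big(\theta,\sqrt Ke(t)\big)\,dt\Big\|_{U^j}\le\delta.$$

Thus $B(\theta)$ imitates a random variable that is uniform on the circle of radius $\sqrt K$ with probability $q(\theta)$, and is zero otherwise. It is essential that $k$ and $\eta$ do not depend on $\Lambda$.

We prove Theorem 2.2 in Section 3. Section 4 collects some tools for the proof of Theorem 2.3, which is given in Section 5. In Section 6 we deduce Theorems 2.1 and 1.1.

## 3. Minimising discrepancy on many scales

We use the following form of Spencer's partial colouring method [19], due to Lovett and Meka [14], as stated in [2, Theorem 4.1].

**Theorem 3.1.** *Let $v_1,\dots,v_m\in\mathbb R^s$ and $x\in[-1,1]^s$, and let $c_j\ge0$ satisfy $\sum_j\exp(-c_j^2/16)\le s/16$. There is $x'\in[-1,1]^s$, with at least $s/2$ coordinates in $\{-1,1\}$, such that $|\langle x'-x,v_j\rangle|\le c_j\|v_j\|_2$ for every $j$.*

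We need a version that favours the early rows. The second half of its proof is the halving method of [13], as used in [17].

**Lemma 3.2.** *Let $v_1,\dots,v_m,x\in[-1,1]^N$, and put $\mu:=\sum_n(1-|x_n|)$. There is $\varepsilon\in\{-1,1\}^N$ with $|\langle\varepsilon-x,v_j\rangle|\le C(j\mu)^{1/4}$ for every $j$.*

*Proof.* Suppose that $s$ coordinates are not yet $\pm1$. Apply Theorem 3.1 to them, with $c_j=0$ for $j\le s/32$ and $c_j^2=32\log(64j/s)$ otherwise. This is allowed, since
$$\frac s{32}+\sum_{j>s/32}\Big(\frac s{64j}\Big)^2\le\frac s{16}.$$
The error in row $j$ is at most $c_j\sqrt s\le C(js)^{1/4}$, and $s$ is at least halved. Iterating from the origin, we see that any $s$ coordinates have a signing $\xi$ with $|\langle\xi,v_j\rangle|\le C(js)^{1/4}$ for all $j$.

Now assume that $\mu>0$ and, by changing signs, that $x_n=1-2p_n$ with $0\le p_n\le1/2$. Round each $p_n$ down to a multiple of $2^{-h_0}$, where $h_0$ is so large that this costs at most $\mu^{1/4}$ in each row.

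For $h=h_0,\dots,1$ in turn, add $2^{-h}\xi$ to those $p_n$ for which $2^hp_n$ is odd. Here $\xi$ is a signing as above, negated if necessary so that $\sum p_n$ does not increase. At most $2^h\mu$ coordinates move, so row $j$ changes by at most $C2^{-h}(j2^h\mu)^{1/4}$. At the end each $p_n$ lies in $\{0,1\}$, and summing over $h$ proves the lemma. ∎

*Proof of Theorem 2.2.* Shift all frequencies by one, so that the $i$th dyadic block consists of the frequencies in $[2^i,2^{i+1})$. Let $\beta_i$ be the largest weight in this block, and let $\mu_i$ be the sum of $1-|x_n|$ over it. Put $\lambda_i:=\beta_i(2^i\mu_i)^{1/4}$.

**Claim.** *For arbitrary non-negative weights on a finite set, there are signs with error at most $C(\sum\lambda_i^2)^{1/2}$.*

*Proof of Claim.* By scaling, we may assume that $\sum\lambda_i^2$ is a small absolute constant, and aim for error at most $1$. We sign the blocks in order. Let $E$ be the error from the blocks before the $i$th, and put $d:=1-|E|^2$. We maintain the conditions
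$$d>0\qquad\text{and}\qquad\Phi_i:=\int_{\mathbb T}d^{-9}\le2,$$
starting from $\Phi_0=1$. Put $N:=2^i$ and
$$W(\theta):=N\int_{\mathbb T}d(\theta')^{-9}\big(1+N\|\theta-\theta'\|\big)^{-2}\,d\theta'.$$

Bernstein's inequality gives $|d'|\le4\pi N$. Hence $d(\theta')\le2d(\theta)$ whenever $\|\theta-\theta'\|\le d(\theta)/4\pi N$, and so $d^{-8}\le CW$. Since $W\le2N$, it follows that $d^{-1}\le CN^{1/8}$. We also have $\int W\le4$ and
$$W(\theta)\le W(\theta')\big(1+N\|\theta-\theta'\|\big)^2.\tag{2}$$
Therefore the sum of $W$ over the $8N$ points of $\frac1{8N}\mathbb Z/\mathbb Z$ is at most $CN$. If we list these points as $\theta_1,\theta_2,\dots$ in decreasing order of $W$, then $l\le CN/W(\theta_l)$.

Let $\Delta$ be the error from the $i$th block, which is linear in $\varepsilon-x$. Apply Lemma 3.2, after normalising the rows, to the functional
$$\ell(\Delta):=18\int d^{-10}\operatorname{Re}(\overline E\Delta)$$
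followed by the real and imaginary parts of $\Delta(\theta_1),\Delta(\theta_2),\dots$. The coefficients of $\ell$ are at most $C\beta_iN^{1/8}\Phi_i$, so we obtain
$$|\ell(\Delta)|\le C\lambda_iN^{-1/8}\Phi_i\qquad\text{and}\qquad|\Delta(\theta_l)|\le C\lambda_iW(\theta_l)^{-1/4}.$$

Interpolation with the de la Vallée Poussin kernel gives
$$|\Delta(\theta)|\le C\sum_l|\Delta(\theta_l)|\big(1+N\|\theta-\theta_l\|\big)^{-2}.$$
By (2), it follows that $|\Delta|\le C\lambda_iW^{-1/4}\le C\lambda_id^2$ everywhere. In particular, $d$ changes by at most $d/2$ along the segment from $E$ to $E+\Delta$. Taylor's theorem for $(1-|z|^2)^{-9}$ now gives
$$\Phi_{i+1}\le\Phi_i+\ell(\Delta)+C\int d^{-11}|\Delta|^2\le\Phi_i\big(1+C\lambda_i2^{-i/8}+C\lambda_i^2\big).$$
The product of all these factors is at most $2$ if $\sum\lambda_i^2$ is small enough. This proves the claim. ∎

Since the weights are non-increasing, $\sum2^i\beta_i^2\le3V$. We may assume that $D>0$. Put $t:=(D/V)^{1/6}$, and apply the claim separately to two sets of indices.

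For the indices with $b_n\le t\beta_i$, where $i$ is the block containing $n$, we have $\sum\lambda_i^2\le3t^2V$. For the other indices we have $\mu_i\le D_i/(t\beta_i)^2$, where $D_i$ is the contribution of the $i$th block to $D$. By Cauchy–Schwarz, $\sum\lambda_i^2\le(3VD)^{1/2}/t$ in this case. Both bounds are $O(V^{2/3}D^{1/3})$, as required. ∎

## 4. Uniformity and matchings

For a bounded real function $g$ on $\mathbb T$ or $\mathbb Z_Q$, and for $k\ge2$, the Gowers norm [7] is defined by
$$\|g\|_{U^k}^{2^k}=\mathbb E_{x,h_1,\dots,h_k}\prod_{\omega\in\{0,1\}^k}g(x+\omega\cdot h).$$
These norms increase with $k$, dominate every Fourier coefficient of $g$, and satisfy
$$\|g\|_{U^k}^{2^k}\le\|g\|_\infty^{2^k-1}\|g\|_1.\tag{3}$$
If $g$ is Lipschitz on $\mathbb T$, then the norm of $x\mapsto g(x/Q)$ on $\mathbb Z_Q$ tends to that of $g$ as $Q\to\infty$. The convergence is uniform given bounds on $|g|$ and on its Lipschitz constant.

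**Lemma 4.1.** *Let $g$ be a random function with $|g|\le A$ and $\mathbb Eg(x)=0$ for each $x$. Suppose that the group is partitioned into sets of measure at most $\kappa$, and that the restrictions of $g$ to these sets are independent. Then $\mathbb E\|g\|_{U^k}^{2^k}\le2^k\kappa A^{2^k}$.*

*Proof.* Except for a proportion $2^k\kappa$ of the pairs $(x,h)$, no point $x+\omega\cdot h$ with $\omega\ne0$ lies in the same set as $x$. The product then has mean zero. ∎

The next lemma is the usual generalised von Neumann inequality (see [8]), with a character included.

**Lemma 4.2.** *Let $Q$ be prime, let $k\ge2$, and let $u_1,\dots,u_k\in\mathbb Z_Q^d$ be pairwise linearly independent. If $g_1,\dots,g_k:\mathbb Z_Q\to[-1,1]$ and $\xi\in\mathbb Z_Q^d$, then*
$$\Big|\mathbb E_y\,e(\xi\cdot y/Q)\prod_ig_i(u_i\cdot y)\Big|\le\|g_1\|_{U^k}.$$

*Proof.* Choose $z_1,\dots,z_k$ with $u_1\cdot z_i\ne0$ for all $i$, and $u_i\cdot z_i=0$ for $i\ge2$. Replace $y$ by $y+\sum t_iz_i$ and average over $t\in\mathbb Z_Q^k$. Everything except $g_1$ is a product of $1$-bounded functions, each independent of some $t_i$. Now apply Cauchy–Schwarz once in each $t_i$. ∎

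Finally, we need Kahn's form [10, Theorem 1.2] of the Frankl–Rödl–Pippenger theorem. A *fractional matching* is a non-negative weighting of the edges of a hypergraph in which the *load* of each vertex (the total weight of the edges containing it) is at most $1$.

**Theorem 4.3.** *For every $k$ and $\delta>0$ there is $\alpha>0$ such that the following holds. Suppose that a $k$-uniform hypergraph has a fractional matching of total weight $t$, in which the edges containing any two given vertices have total weight at most $\alpha$. Then it has a matching with at least $(1-\delta)t$ edges.*

## 5. Signing one block

We will use the standard formula for a quadratic oscillatory integral. For $\chi\in C_c^\infty(\mathbb R)$ and real $P\ne0$, uniformly in $\xi\in\mathbb R$,
$$\int\chi(s)e\big(Ps^2/2-\xi s\big)\,ds=\frac{e\big(\operatorname{sgn}(P)/8-\xi^2/2P\big)}{\sqrt{|P|}}\Big(\chi(\xi/P)+O_\chi(1/|P|)\Big).\tag{4}$$
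A *cutoff* is a smooth function $\chi:\mathbb R\to[0,1]$ with compact support in $(-1/2,1/2)$.

### 5.1. The auxiliary function

The function $F$ in the next lemma, and its construction, are taken from [16, 17]. We give the proof because we also need the density $\nu$, which exploits the fact that one cluster of frequencies carries a fixed share of the mass.

**Lemma 5.1.** *Let $\rho$ be as in Theorem 2.3, and let $\delta>0$. There exist*
- *a finite set $U=-U\subset\mathbb Z^d$ of at least four primitive vectors, no two distinct ones parallel unless they are opposite,*
- *a vector $v\in\mathbb R^d$ with $w_u:=|u\cdot v|>0$ for all $u\in U$,*
- *a real function $F(y)=\sum_{u\in U}c_ue(u\cdot y)$ on $\mathbb T^d$, and*
- *an even trigonometric polynomial $\nu\ge0$ on $\mathbb T^d$ with mean $1$,*

*with the following properties.*

*(a) We have $|F|\le1$, $\sum|c_u|^2\ge1-\delta$, and $|c_u|^2\le w_u$ for all $u$.*

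*(b) Let $\pi_u(\theta):=\sum_l\hat\nu(lu)e(l\theta)$ be the density of $u\cdot y$ when $y$ has density $\nu$. Then $\pi_u\ge1/2$ and $\big|\sum_uw_u\pi_u-\rho\big|\le\delta\rho$.*

*Proof.* We prove the lemma with errors $O(\delta)$, which suffices. Set $p_0=0$ and
$$p_i=p_{i-1}+\tfrac12(1-p_{i-1}^2)\cos(2\pi y_i).$$
Then $|p_i|\le1$, and $\int p_i^2-\int p_{i-1}^2\ge\frac18(1-\int p_{i-1}^2)^2$. So we may fix $i\ge2$ such that $p:=p_i$ satisfies $\int p^2\ge1-\delta$.

Every frequency $s$ of $p$ has last non-zero coordinate $\pm1$. The frequencies $\pm(1,0,\dots,0)$ together carry mass $1/8$, and every other frequency has a non-zero coordinate after the first. Let $s_1,\dots,s_D$ represent the frequencies up to sign, and choose $v_0$ orthogonal to none of them.

For each $l$, choose $W_l^0$ orthogonal to $s_l$ and to no other representative. Then choose $W_l^1$ so that
$$|s_l\cdot W_l^1|\prod_{l'\ne l}|s_l\cdot W_{l'}^0|=|\hat p(s_l)|^2/|s_l\cdot v_0|.$$
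For a small enough fixed $t>0$, the vectors $W_l:=W_l^0+tW_l^1$ satisfy
$$\Delta_s:=\prod_l|s\cdot W_l|=(1+O(\delta))\,t|\hat p(s)|^2/|s\cdot v_0|$$
for every frequency $s$. Take a cutoff with $(\int\chi^2)^D\ge1-\delta$. For large $P$, consider the smooth function on $\mathbb T^{i+D}$ given by
$$F_0(y,z)=\prod_l\chi(z_l)\cdot p\Big(y+\frac P2\sum_lW_lz_l^2\Big),\qquad z\in[-\tfrac12,\tfrac12]^D.$$

Let $U$ consist of the pairs $(s,n)$ with $s$ a frequency of $p$ and $|n_l|\le P|s\cdot W_l|/2$ for all $l$. These vectors are primitive, and parallel ones are equal or opposite. There are $(1+o(1))P^D\Delta_s$ of them for each $s$, and (4) gives
$$|\hat F_0(s,n)|^2\le(1+o(1))|\hat p(s)|^2/P^D\Delta_s.$$
Repeated integration by parts shows that the coefficients outside $U$ have absolute sum $o(1)$.

Let $F$ be the part of $F_0$ with frequencies in $U$, divided by $1+\delta$, and put $v:=(1+C\delta)(v_0,0)/tP^D$. For large $P$, property (a) holds, and $\sum_nw_{(s,n)}=(1+O(\delta))|\hat p(s)|^2$ for each $s$.

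Finally, put $g:=8\rho-7\ge1/2$. Let $\nu(y,z)$ be $g(y_1)$ times a Fejér kernel of large degree in each $z_l$. If $u=(s,n)$ with $s\ne\pm(1,0,\dots,0)$, then $\pi_u=1$. Otherwise $\pi_u$ is an average of translates of $g$, and is uniformly within $\delta$ of $g$. Hence
$$\sum_u w_u\pi_u=(1+O(\delta))\big(\tfrac18g+\tfrac78\big)=(1+O(\delta))\rho,$$
which is (b). ∎

### 5.2. Proof of Theorem 2.3

Let $\delta_1>0$ be small in terms of $\delta$ and $j$, and apply Lemma 5.1 with $\delta_1$. Let $U_+$ contain one vector from each pair $\pm u$, and put $k:=|U_+|$.

Choose an integer $L$, and odd integers $L_u$ for $u\in U_+$, with $w_uL+1\le L_u\le(1+\delta_1)w_uL$. Then
$$S:=\sum_{u\in U_+}L_u\pi_u=(1+O(\delta_1))L\rho/2.\tag{5}$$
The remaining parameters are chosen in the following order:
1. a small $\eta$ and a large integer $M$, neither depending on $\Lambda$;
2. a large prime $Q$, depending also on $\Lambda$;
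3. a small $\kappa$;
4. a large $N_0$.

For a test function $\Gamma$, write $\Gamma^*(\theta):=\int_0^1\Gamma(\theta,\sqrt Ke(t))\,dt-\Gamma(\theta,0)$.

**Step 1: random slots.** Divide $\{1,\dots,(Q-1)/2\}$ into *cells* of $M$ consecutive integers, ignoring fewer than $M$ left over. Associate to each cell the union of the arcs $[x-\frac12,x+\frac12]/Q$ over its elements $x$. Independently for each cell, do the following.

- Switch the cell on with probability equal to the minimum of $q$ on its arc.
- If it is on, give it type $u\in U_+$ with probability $L_u\pi_u/S$, evaluated at the midpoint of its arc.
- Choose a uniformly random residue class modulo $L_u$. The *slots* of the cell are its subintervals of $L_u$ integers that are centred in this class.

Let $C_u\subset\mathbb Z_Q$ consist of the centres of the slots of type $u$, together with their negatives. Let $G\subset\mathbb T$ be the union of the arcs of the cells that are on, together with their negatives. Note that $q>0$ on $G$. Define
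$$f_u(x):=1_{C_u}(x)\,\frac{KS}{\rho\,\pi_u}\Big(\frac xQ\Big).$$

These functions have an upper bound that is independent of $\eta$, $M$, $Q$ and $q$. Outside a proportion $O(L/M)+o(1)$ of $\mathbb Z_Q$, we have $\mathbb Ef_u(x)=(Kq/\rho)(x/Q)+o(1)$, where $o(1)$ refers to $Q\to\infty$. Similarly, $\|\mathbb E1_G-q\|_1=o(1)$. Moreover $K\int q=1+O_\rho(\eta)$, since the Fourier coefficients of $Kq/\rho-1$ are at most $\eta$.

By (3), Lemma 4.1 and Markov's inequality, if $M$ and then $Q$ are large enough, we can therefore fix an outcome with
$$\|f_u-1\|_{U^k}\le2\eta,\qquad K|G|\le1+\delta_1,\qquad\|(1_G-q)\Gamma^*\|_{U^j}\le\delta/4\tag{6}$$
for every $u\in U_+$ and every given $\Gamma$.

**Step 2: a matching.** Put $H_0:=Q/KL$. Form a $k$-uniform hypergraph whose vertices are the pairs $\{x,-x\}$ with $x\in\bigcup_uC_u$. Each $y\in\mathbb Z_Q^d$ with $u\cdot y\in C_u$ for all $u\in U_+$ gives an edge $\{\{\pm u\cdot y\}:u\in U_+\}$, to which it contributes weight
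$$(1-C_1\delta_1)H_0Q^{-d}\,\nu(y/Q)\prod_{u\in U_+}f_u(u\cdot y).$$
Here $C_1$ is a large absolute constant. Let $m_u(x)$ be the average of $\nu(y/Q)\prod_{u'}f_{u'}(u'\cdot y)$ over those $y$ with $u\cdot y=x$. Since $u$ is primitive and $Q$ is large, the corresponding average of $\nu(y/Q)$ alone is $\pi_u(x/Q)$.

Test $m_u-\pi_uf_u$ against its sign, expand $\nu$ in characters, and telescope $\prod_{u'\ne u}f_{u'}-1$. Each resulting term contains a factor $f_{u'}-1$, and so is controlled by Lemma 4.2 and (6). If $\eta$ is small enough, we obtain
$$\sum_{u\in U_+}\|m_u-\pi_uf_u\|_{L^1(\mathbb Z_Q)}\le\delta_1,\tag{7}$$
where the norm is an average. In the same way, the total weight is $(1-O(\delta_1))H_0$.

The load of a vertex $\{\pm x\}$ with $x\in C_u$ is $(1-C_1\delta_1)(H_0/Q)(m_u(x)+m_u(-x))$. If $m_u$ were equal to $\pi_uf_u$, this would be $(1-C_1\delta_1)\,2S/L\rho$, which is at most $1$ by (5). So by (7), the loads exceed $1$ by at most $\delta_1H_0$ in total. Reducing the weights at each overloaded vertex in turn leaves a fractional matching of weight $(1-O(\delta_1))H_0$.

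Two vertices of the same type lie in no common edge. Two vertices of different types lie in the edges of at most $4Q^{d-2}$ vectors $y$, whose total weight tends to $0$ as $Q\to\infty$. By Theorem 4.3, there is a matching given by vectors $y_1,\dots,y_H$, with $(1-C\delta_1)H_0\le H\le H_0$. Consequently:

$(*)$ The arcs with centre $-u\cdot y_h/Q$ and length $w_u/KH_0=w_uL/Q$, for $u\in U$ and $1\le h\le H$, are disjoint and lie in $G$.

**Step 3: the waves.** Let $\kappa\le\delta_1/H_0$ be small. Cut $J$ from left to right into *pieces*, the piece $I$ that starts at $n_I$ having length $\ell_I=\lfloor\kappa n_I\rfloor$. Ignore a final incomplete piece, whose mass is at most $\kappa$. Let $b_I$ be the least weight on $I$, and put $\mu_I:=\ell_Ib_I^2\le\kappa$. Summation by parts gives
$$\sum_I\sum_{n\in I}(b_n^2-b_I^2)\le\kappa\sum_In_I\big(b_{n_I}^2-b_I^2\big)\le3\kappa,$$
so $\sum\mu_I\ge1-4\kappa$.

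Note that $\sum_In_I^{-1/2}=O(\kappa^{-1}N_0^{-1/2})$. We may therefore discard the pieces with $\mu_I<n_I^{-1/2}$ at negligible cost. Greedily place the remaining pieces in $H$ bins of capacity $1/H_0$, the piece $I$ having size $\mu_I$. The pieces that are placed have total size at least $1-C\delta_1$.

Give the pieces in each bin non-overlapping subintervals of $[-1/2H_0,1/2H_0]$, of lengths $\mu_I$ and with midpoints $t_I$. For $I$ in bin $h$, put $\theta_I:=y_h/Q+t_Iv/K$. By $(*)$, the open arcs $A_{I,u}$ with centre $-u\cdot\theta_I$ and length $w_u\mu_I/K$ are disjoint. Their union $A$ lies in $G$.

Fix a cutoff with $\int\chi^2\ge1-\delta_1$, and let $\omega_I\in\mathbb T^d$ be arbitrary for now. For $n$ in a placed piece $I$, define
$$x_n:=\frac{b_I}{b_n}\,\chi(s)\,F\Big(\omega_I+n\theta_I+\frac{\ell_I\mu_Is^2}{2K}v\Big),\qquad s:=\frac{n-n_I}{\ell_I}-\frac12.$$
Put $x_n:=0$ for the other $n\in J$. Then $|x_n|\le1$.

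To compute $X(\theta):=\sum b_nx_ne(n\theta)$, expand $F$ and apply Poisson summation to each pair $(I,u)$. Represent $\theta+u\cdot\theta_I$ in $[-\frac12,\frac12]$. The zeroth term is given by (4), with $P=(u\cdot v)\ell_I\mu_I/K$. The other terms contribute $O(1/\ell_I)$, by two integrations by parts. The error for each piece is thus $O_{F,v,K,\chi}(1/\ell_I\mu_I)$, and these errors sum to $O_{F,v,K,\chi}(\kappa^{-2}N_0^{-1/2})$. Hence, for large $N_0$, we have $\|X-X_0\|_\infty\le\delta_1$, where
$$X_0(\theta):=\sum_{I,u}\sqrt{K/w_u}\;c_u\,e(u\cdot\omega_I)\,\chi_{I,u}(\theta).$$
Here $\chi_{I,u}$ does not depend on $\omega_I$, and $|\chi_{I,u}|$ is $\chi$ rescaled to the arc $A_{I,u}$. By Lemma 5.1(a),
$$|X_0|\le\sqrt K\,1_A\qquad\text{and}\qquad\|X_0\|_2^2=\sum_u|c_u|^2\cdot\sum_I\mu_I\cdot\int\chi^2\ge1-C\delta_1.\tag{8}$$

It follows that $\sum b_n^2(1-|x_n|)\le\sum b_n^2-\|X\|_2^2\le C\delta_1$. Theorem 2.2, with $V\le3$, now gives signs such that
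$$\|B-X_0\|_\infty\le C\delta_1^{1/6}.$$
Since $q>0$ on $A$, this proves (i), for every choice of the $\omega_I$.

**Step 4: random phases.** Let $X_1$ be the function that is zero off $A$ and has modulus $\sqrt K$ on $A$, with the same argument as $X_0$. On $A_{I,u}$, we take it to be $e(u\cdot\omega_I)$ times a function that does not depend on $\omega_I$; this can be arranged also where $X_0$ vanishes. By (6) and (8), $\int_G(K-|X_0|^2)\le C\delta_1$. Therefore $\|X_1-X_0\|_2^2\le C\delta_1$ and $|G\setminus A|\le C\delta_1$.

Choose the $\omega_I$ independently and uniformly at random. For each $\theta\in A$, the value $X_1(\theta)$ is then uniform on the circle of radius $\sqrt K$. So the function
$$\Gamma(\theta,X_1(\theta))-\Gamma(\theta,0)-1_A(\theta)\Gamma^*(\theta)$$
has mean zero at each point. It vanishes off $A$, and its restrictions to the sets $\bigcup_uA_{I,u}$ are independent. These sets have measure at most $2\kappa$. By Lemma 4.1, if $\kappa$ is small, we can fix the $\omega_I$ so that this function has $U^j$ norm at most $\delta/4$ for every given $\Gamma$.

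The function in (ii) is the sum of this function, $(1_G-q)\Gamma^*$, and
$$\Gamma(\theta,B)-\Gamma(\theta,X_1)+(1_A-1_G)\Gamma^*.$$
The last expression is bounded by $4$ and has $L^1$ norm $O(\delta_1^{1/6})$. Thus (ii) follows from (3) and (6), provided that $\delta_1$ is small enough. ∎

## 6. The random walk

Set $\gamma:=10^{-3}$. We first describe the ideal walk and use it to define $\Psi$. We then imitate it with signs.

### 6.1. The ideal walk

Let $f_0$ be a polynomial with real coefficients such that $r:=1-\|f_0\|_2^2>0$ and $1-|f_0|^2\ge0.98r$ everywhere. We call such a polynomial a *starting point*. Define
$$\tau:=\frac r2,\qquad\mu:=r-(1+2\gamma)\tau,\qquad\rho:=\frac{1-|f_0|^2-(1+2\gamma)\tau}{\mu}.$$
Then $\rho$ is even, has mean $1$, and satisfies $15/16\le\rho\le3/r$. Put
$$K:=\frac6{\gamma r^2},\qquad T:=\Big\lceil\frac{300}{\gamma^3r^3}\Big\rceil,\qquad m:=\frac\mu T,\qquad\alpha:=\sqrt{mK}\le\frac{\gamma r}{10}.$$
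For $z\in\mathbb C$, let $\varphi(z)$ be the point of $[0,1]$ nearest to $(1-|z|^2-\tau)/\gamma\tau$.

For each $\theta$, define a Markov chain with $Z_0=f_0(\theta)$ as follows. For $0\le t<T$, put
$$p_t(\theta):=\mathbb E\varphi(Z_t),\qquad q_t(\theta,z):=\frac{\varphi(z)\rho(\theta)}{Kp_t(\theta)}.$$
With probability $q_t(\theta,Z_t)$, let $Z_{t+1}$ be $Z_t$ plus a uniformly random number of modulus $\alpha$. Otherwise let $Z_{t+1}=Z_t$.

**Lemma 6.1.** *For every $t<T$ we have $p_t\ge\gamma\tau$, and hence $0\le q_t\le1$.*

*Proof.* We use induction on $t$. Each earlier step increased $\mathbb E|Z|^2$ by exactly $\alpha^2\rho/K=m\rho$. Therefore
$$\mathbb E\big(1-|Z_t|^2\big)=1-|f_0|^2-tm\rho\ge(1+2\gamma)\tau.$$
Since $1-|z|^2\le(1+\gamma)\tau+\varphi(z)$ for every $z$, it follows that $p_t\ge\gamma\tau$. The bound $q_t\le1$ follows from the choice of $K$. ∎

Let $A_t$ be the transition operator,
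$$A_t\Gamma(\theta,z):=(1-q_t(\theta,z))\Gamma(\theta,z)+q_t(\theta,z)\int_0^1\Gamma(\theta,z+\alpha e(s))\,ds.$$
By induction on $t$, the function $p_t$ is even and Lipschitz, and $A_t$ preserves the class of bounded Lipschitz functions. For $s\le t<T$, define
$$\Gamma_{t,t}(\theta,z):=\varphi(z)/p_t(\theta),\qquad\Gamma_{s,t}:=A_s\cdots A_{t-1}\Gamma_{t,t}.$$
Then $\Gamma_{0,t}(\theta,f_0(\theta))=1$. Let $C_0\ge1$ bound the suprema and Lipschitz constants of all these functions.

We now choose parameters backwards, for $t=T-1,\dots,0$. Take $j_t\ge2$ and $0<\delta_t\le\gamma r/10T$ such that
$$j_t\ge k_s\quad\text{and}\quad\delta_t\le\eta_s/C_0T\qquad\text{for all }s>t.$$
Let $k_t$ and $\eta_t$ be given by Theorem 2.3 for $\rho$, $K$, $\delta_t$ and $j_t$.

If $g$ is a polynomial of degree less than $n$ with $|g|\le1$, then Bernstein's inequality bounds the Lipschitz constant of $\theta\mapsto q_t(\theta,g(\theta))$ in terms of $f_0$, $t$ and $n$. Let $N_0(f_0,t,n)$ be the corresponding threshold in Theorem 2.3.

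For each $n\ge0$, fix a finite set $\mathcal F_n$ that is $\gamma/100(n+1)$-dense, in the supremum norm, in the set of real polynomials of degree less than $n$ that are bounded by $1$. Define $\Psi(n)$ to be the least integer that is at least $2n+2$ and at least $N_0(f_0,t,n)$ for all starting points $f_0\in\mathcal F_0\cup\dots\cup\mathcal F_n$ and all $t<T(f_0)$.

### 6.2. Imitating the walk

*Proof of Theorem 2.1.* Let $c>0$ be a sufficiently small absolute constant. We first note that (1) implies
$$R_l\ge\frac1{l+1}\qquad\text{and}\qquad(l+1)a_l^2\le2^9cR_l^8\qquad\text{for all }l\ge0.\tag{9}$$
The first bound follows by induction from $R_{l+1}\ge R_l-R_l^2/2$. For the second, monotonicity gives
$$(l+1)a_l^2\le2\big(R_{\lfloor l/2\rfloor}-R_{l+1}\big)\le2cR_{\lfloor l/2\rfloor}^8,$$
and (1) gives $R_{\lfloor l/2\rfloor}\le2R_l$.

Let $f$ be the given good partial sum, and write $R:=R_n=1-\|f\|_2^2$. By (9), there is $f_0\in\mathcal F_n$ with $\|f-f_0\|_\infty\le\gamma R/100$. Then $|r-R|\le\gamma R/50$, and $f_0$ is a starting point. We use the notation of Section 6.1, noting that $T\le CR^{-3}$ and $m\ge R^4/C$.

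Put $n_0:=n$. For $0\le t<T$, define a *gap* $[n_t,\Psi(n_t))$, followed by a *block* $J_t:=[\Psi(n_t),n_{t+1})$. Here $n_{t+1}$ is least such that $\sum_{l\in J_t}a_l^2\ge m$.

By (1) and (9), each gap and its block together have mass at most $m+CcR^8$. The total is at most $\mu+CcR^5<R$, so all the blocks exist. By (9), the weights $a_l/\sqrt m$, $l\in J_t$, are $\Psi(n_t)$-regular.

Sign each gap using Theorem 2.2 with $x=0$. Here $D\le V\le CcR^8$, so the terms in all the gaps sum to a polynomial $E$ with
$$\|E\|_\infty\le CT\sqrt c\,R^4\le\gamma R/10.$$

Now put $g_0:=f_0$. We will sign the blocks in turn, and set
$$g_{t+1}:=g_t+\sum_{l\in J_t}\varepsilon_la_le(l\theta).$$
We maintain the bounds
$$|g_t|\le\sqrt{1-\tau}+\alpha+\sum_{s<t}\delta_s\tag{10}$$
and
$$\big\|\Gamma_{s+1,t'}(\theta,g_{s+1}(\theta))-\Gamma_{s,t'}(\theta,g_s(\theta))\big\|_{U^{j_s}}\le C_0\delta_s\qquad\text{for }s<t,\ s<t'<T.\tag{11}$$
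Both hold when $t=0$. Suppose that they hold for some $t<T$, and put $q(\theta):=q_t(\theta,g_t(\theta))$. This function is even, and $Kq/\rho=\Gamma_{t,t}(\theta,g_t(\theta))$. Summing (11) over $s<t$, with $t'=t$, gives
$$\|Kq/\rho-1\|_{U^{k_t}}\le\sum_{s<t}C_0\delta_s\le\eta_t.$$

The polynomial $g_t$ has degree less than $n_t$, and $|g_t|\le1$ by (10). By the definition of $\Psi$, we may therefore apply Theorem 2.3 to the block $J_t$. We do so with the test functions
$$(\theta,z)\mapsto C_0^{-1}\,\Gamma_{t+1,t'}\big(\theta,g_t(\theta)+\sqrt m\,z\big),\qquad t<t'<T.$$
Since $\Gamma_{t,t'}=A_t\Gamma_{t+1,t'}$, part (ii) is exactly (11) for $s=t$.

If $|g_t(\theta)|\ge\sqrt{1-\tau}$, then $q(\theta)=0$, and by part (i) the block has modulus at most $\delta_t$ at $\theta$. At every other point it has modulus at most $\alpha+\delta_t$. This proves (10) for $t+1$, and completes the induction.

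Put $n':=n_T$. The new partial sum is $f'=g_T+(f-f_0)+E$. By (10), we have $|f'|\le\sqrt{1-\tau}+\gamma r/2$, and so
$$1-|f'|^2\ge(1-3\gamma)\tau.$$
On the other hand, the blocks have total mass at least $Tm=\mu$, so
$$1-\|f'\|_2^2=R_{n'}\le R-\mu\le(1+3\gamma)\tau.$$
Hence $f'$ is good and $R_{n'}\le0.6R$, as required. ∎

The main theorem now follows at once.

*Proof of Theorem 1.1.* Start from the zero polynomial and apply Theorem 2.1 repeatedly. This defines all the signs, and gives a subsequence of the partial sums of $f=\sum\varepsilon_na_ne(n\theta)$ that is bounded by $1$. The partial sums converge to $f$ in $L^2$, so $|f|\le1$ almost everywhere. Since $\int|f|^2=\sum a_n^2=1$, it follows that $|f|=1$ almost everywhere. ∎
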